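\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\tv}{\mathrm{TV}}
\newcommand{\BV}{\mathbf{BV}}
\newcommand{\Lp}[1]{\mathbf{L}^{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tree}{\mathcal{T}}
\newcommand{\Hf}{$(\boldsymbol{f})$}
\newcommand{\Hg}{$(\boldsymbol{\gamma})$}
\newcommand{\Hb}{$(\boldsymbol{b})$}
\newcommand{\HS}{$(\boldsymbol{S})$}

\title{On Conservation Laws with Boundary and $\mathbf{L}^\infty$ Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  \noindent We extend the Glimm--Lax existence theorem to genuinely
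  nonlinear $2\times2$ systems with a non-characteristic boundary. The
  initial datum need only be small in $\Lp\infty$. The boundary datum
  must also have a small square function, but may have infinite
  variation on every interval. The extra requirement is sharp: for a
  generic flux, a modulus of continuity of the boundary datum keeps
  the solution small if and only if it satisfies the square Dini
  condition. Under Lipschitz boundary forcing of size $a$, solutions
  stay small for a time whose logarithm is, in the worst case, of order
  $a^{-2}$. In an isentropic gas, a piston that never retreats and
  whose velocity is continuous and arbitrarily small can create vacuum
  in finite time.

  \medskip

  \noindent\textit{2020 Mathematics Subject Classification:} 35L50,
  35L65, 35L67.
\end{abstract}

\section{Introduction}

We study the initial boundary value problem (IBVP) for two
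conservation laws
\begin{equation}
  \label{eq:IBVP}
  \left\{
    \begin{array}{l@{\qquad}l}
      \partial_t u+\partial_x f(u)=0 & x>\gamma(t)\\
      b\bigl(u(t,\gamma(t)+)\bigr)=g(t) & t>0\\
      u(0,x)=u_o(x) & x>\gamma(0)
    \end{array}
  \right.
\end{equation}
with data of unbounded variation. The system is strictly hyperbolic
and genuinely nonlinear. One characteristic leaves the domain through
the Lipschitz boundary $\gamma$ and the other enters it, so that one
scalar quantity $b(u)$ is prescribed there.

For data of small total variation, problem~\eqref{eq:IBVP} is well
understood, also for $n\times n$ systems. See \cite{Amadori, Goodman,
  NishidaSmoller, SableTougeron} for existence, \cite{AmadoriColombo,
  DonadelloMarson} for stability and \cite{AnconaMarsonSpinolo} for
recent work on characteristic boundaries. Our starting point is the
paper \cite{ColomboGuerra} by Colombo and Guerra, where a Lipschitz
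process is constructed and its traces along non-characteristic curves
are estimated.

Without boundary, much less is needed. Glimm and Lax \cite{GlimmLax}
proved that genuinely nonlinear $2\times2$ systems have global
solutions for all data that are small in $\Lp\infty$. Their assumption
on the geometry of the wave curves was removed by Bianchini, Colombo
and Monti \cite{BianchiniColomboMonti}. Source terms are treated in
\cite{HaspotJana}, and data of finite $p$-variation, $p\le3/2$, in
\cite{Glass}. To our knowledge, rough boundary data have been admitted
only for special systems that possess invariant regions, such as
Temple systems \cite{AnconaGoatin} and isentropic gas dynamics
\cite{Takeno}, where vacuum is allowed.

We determine what becomes of the Glimm--Lax theorem in the presence of
a boundary. Its literal analogue is false: no bound on $u$ follows
from the smallness of $u_o$ and $g$ in $\Lp\infty$. The missing
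quantity is
\begin{equation}
  \label{eq:square}
  [g]_T=\sup_{0<t<T}
  \left(\int_0^t\!\!\int_0^t
    \frac{|g(s)-g(s')|^2}{(2t-s-s')^2}\,ds\,ds'\right)^{1/2}.
\end{equation}
Theorem~\ref{thm:main} gives an entropy solution on $[0,T[$, where
$T=+\infty$ is allowed, as soon as
$\|u_o\|_{\Lp\infty}+\|g\|_{\Lp\infty}+[g]_T$ is small. This covers
boundary data in $\mathbf{H}^{1/2}\cap\Lp\infty$, those of finite
quadratic variation and, on bounded time intervals, those whose
modulus of continuity $\omega$ satisfies
\begin{equation}
  \label{eq:Dini}
  \int_0^1\omega(r)^2\,\frac{dr}{r}<+\infty .
\end{equation}
In particular, any H\"older exponent is allowed.
Theorem~\ref{thm:sharp} shows that \eqref{eq:Dini} is also necessary.
We further obtain the lifespan of small solutions under persistent
forcing, see Corollary~\ref{cor:life}, and the formation of vacuum in
front of an arbitrarily slow piston, see Theorem~\ref{thm:piston}.

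The mechanism is as follows. An incoming shock of size $a$ changes the
outgoing Riemann invariant by about $a^3$, with a fixed sign. An
outgoing characteristic can meet about $1/a$ such shocks each time its
distance from the boundary is halved. It thus collects $a^2$ at each
of infinitely many scales, and reaches the boundary before genuine
nonlinearity can damp the gain. The main work is to bound the sum of
these increments in terms of \eqref{eq:square}. The obstacle is that
outgoing shocks can accompany the characteristic through all scales,
so that any error proportional to a power of their size adds up to
infinity. We therefore use a weighted entropy estimate outside a thin
cone around the characteristic. Inside the cone, we use a front
tracking approximation whose incoming waves are renewed at every
scale.

Several classical ideas enter the proof: the decay of positive waves
\cite{BressanColomboDecay, GlimmLax}, Lax's integrating factor
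\cite{Lax}, wave tracing \cite{Liu}, front tracking in Riemann
coordinates \cite{BressanColombo} and the relative entropy of Dafermos
and DiPerna, see \cite{Dafermos}. We do not prove uniqueness when the
data have infinite variation, and we do not consider source terms.

Section~\ref{sec:Existence} states the existence result and
Section~\ref{sec:Sharp} the results on its optimality. The two
remaining sections contain the proofs.

\section{The IBVP with Bounded Data}
\label{sec:Existence}

Our assumptions on \eqref{eq:IBVP} are the following.

\begin{description}
\item[\Hf] $f\colon\Omega\to\R^2$ is smooth on an open neighborhood
  $\Omega\subseteq\R^2$ of $0$. The matrix $Df$ has real eigenvalues
  $\lambda_1<\lambda_2$, with right eigenvectors $r_1,r_2$, and both
  fields are genuinely nonlinear.
\item[\Hg] $\gamma\colon\R^+\to\R$ is Lipschitz and there is $c>0$
  such that $\lambda_1(u)+c\le\dot\gamma(t)\le\lambda_2(u)-c$ for all
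  $u\in\Omega$ and a.e.~$t$.
\item[\Hb] $b\colon\Omega\to\R$ is smooth, $b(0)=0$ and
  $Db(0)\,r_2(0)\ne0$.
\end{description}

Functions of bounded variation are taken right continuous. For
$T\in\,]0,+\infty]$, let
$\mathbb{D}_T=\{(t,x)\colon 0\le t<T,\ x>\gamma(t)\}$. The notion of
solution is that of \cite[Definition~2.1]{ColomboGuerra}, with $\Lp1$
replaced by $\Lp1_{\mathrm{loc}}$.

\begin{definition}
  \label{def:sol}
  A bounded map $u\colon\mathbb{D}_T\to\Omega$ solves \eqref{eq:IBVP}
  if
  \begin{enumerate}
  \item the map $t\mapsto u(t)$, with $u$ extended by zero, is
    continuous in $\Lp1_{\mathrm{loc}}(\R)$ and $u(0)=u_o$;
  \item for a.e.~$t$, the essential limit of $b(u(t,x))$ as
    $x\to\gamma(t)+$ is $g(t)$;
  \item $u$ is a weak entropy solution in the interior of
    $\mathbb{D}_T$.
  \end{enumerate}
\end{definition}

We rely on the following facts from the small $\BV$ theory.

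\begin{proposition}[{\cite[Theorem~2.2, Proposition~2.3 and
    Section~4]{ColomboGuerra}}]
  \label{prop:CG}
  Let \Hf, \Hg, \Hb\ hold with a state $U$ in place of $0$. There are
  positive $\eta_o,L_o$, locally uniform in $U$, such that if
  \[
    e=\|u_o-U\|_{\Lp\infty}+\tv(u_o)+\|g\|_{\Lp\infty}+\tv(g)
    \le\eta_o ,
  \]
  then front tracking approximations converge to a global solution of
  \eqref{eq:IBVP}. These solutions form a process with finite
  propagation speed, and
  \begin{enumerate}[1)]
  \item $\|u(t)-U\|_{\Lp\infty}+\tv(u(t))\le L_o\,e$;
  \item $\|u(t)-u'(t)\|_{\Lp1}\le L_o\bigl(\|u_o-u_o'\|_{\Lp1}
    +\|g-g'\|_{\Lp1([0,t])}\bigr)$ for any two of them;
  \item $\int_0^{+\infty}
    \tv\bigl(u(t);\,]\gamma(t),\gamma(t)+r[\,\bigr)\,dt\le L_o\,e\,r$
    for all $r>0$.
  \end{enumerate}
\end{proposition}

To get 3), apply \cite[Proposition~2.3]{ColomboGuerra} to consecutive
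translates of $\gamma$, add the resulting inequalities and refine the
partition.

We call a solution \emph{regular} if it is obtained by patching such
local solutions. Precisely, for each $T'<T$ we require that
$\tv(u(t))$ be bounded on $[0,T']$, and that $[0,T']$ split into
finitely many intervals with the following property. The strip over
each interval is covered by domains of determinacy in which $u$ is a
trajectory of the above process or of the Standard Riemann Semigroup
$\mathcal{S}$ of \cite[Chapter~9]{Bressan}. By the process property
and finite propagation speed, given data have at most one regular
solution. For the same reason, a regular solution agrees with the
small $\BV$ solution in every domain of determinacy whose data are
small in $\BV$.

\begin{theorem}
  \label{thm:main}
  Let \Hf, \Hg, \Hb\ hold. There are positive $\delta_o,C_o$ with the
  following property. Let $T\in\,]0,+\infty]$ and let $u_o,g$ be
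  measurable functions such that
  \[
    \delta=\|u_o\|_{\Lp\infty}+\|g\|_{\Lp\infty([0,T[)}+[g]_T
    \le\delta_o .
  \]
  Then \eqref{eq:IBVP} has a solution $u$ on $\mathbb{D}_T$ such that
  \begin{enumerate}[1)]
  \item $\|u\|_{\Lp\infty}\le C_o\,\delta^{1/5}$;
  \item $\tv\bigl(u(t);[x-r,x+r]\bigr)\le C_o$ whenever $0<t<T$ and
    $0<2r\le\min\{t,x-\gamma(t)\}$;
  \item if $u_o\in\BV$ and $g\in\BV_{\mathrm{loc}}([0,T[)$, with
    variations of any size, then $u$ is regular.
  \end{enumerate}
\end{theorem}

We have not tried to optimize the exponent in 1). The seminorm
\eqref{eq:square} is invariant under the scaling of the equation. It
can be estimated as follows, where $V_p(g)$ is the $p$-variation,
defined by $V_p(g)^p=\sup\sum_k|g(t_{k+1})-g(t_k)|^p$ over increasing
finite sequences.

\begin{proposition}
  \label{prop:classes}
  The number $[g]_T^2$ is bounded by each of
  \[
    \int_0^T\!\!\int_0^T\frac{|g(s)-g(s')|^2}{|s-s'|^2}\,ds\,ds',
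    \qquad
    2\int_0^T\omega(r)^2\,\frac{dr}{r},
    \qquad
    2\,V_2(g)^2 ,
  \]
  where $\omega$ is any nondecreasing function with
  $|g(s)-g(s')|\le\omega(|s-s'|)$.
\end{proposition}

\section{The Optimality of the Condition on the Boundary Data}
\label{sec:Sharp}

Shock and rarefaction curves always have a contact of second order. We
now assume that the contact is no better in the incoming family.

\begin{description}
\item[\HS] The $2$-shock curve and the $2$-rarefaction curve through
  $0$ do not have a contact of third order.
\end{description}

This condition holds for a generic $f$ and for isentropic gas
dynamics, and fails for Temple systems. By a \emph{modulus} we mean a
continuous, concave, nondecreasing function $\omega$ on $\R^+$ with
$\omega(0)=0$.

\begin{theorem}
  \label{thm:sharp}
  Let \Hf, \Hg, \Hb, \HS\ hold. There is $\rho_o>0$ such that, for
  every modulus $\omega$, the following statements are equivalent:
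  \begin{enumerate}[i)]
  \item $\omega$ satisfies \eqref{eq:Dini};
  \item there are $\delta,T>0$ such that, for $u_o=0$ and every
    Lipschitz $g$ with $|g|\le\delta$ and
    $|g(s)-g(s')|\le\delta\,\omega(|s-s'|)$, the regular solution
    exists on $\mathbb{D}_T$ and $\|u\|_{\Lp\infty}\le\rho_o$.
  \end{enumerate}
\end{theorem}

The same threshold governs large times. Let $T(a)$ be the supremum of
the times $T$ such that, for $u_o=0$ and every $g$ with $|g|\le a$ and
Lipschitz constant at most $a$, the regular solution exists on
$\mathbb{D}_T$ and $\|u\|_{\Lp\infty}\le\rho_o$.

\begin{corollary}
  \label{cor:life}
  Under the assumptions of Theorem~\ref{thm:sharp}, there is $C>0$
  such that $C^{-1}a^{-2}\le\ln T(a)\le C\,a^{-2}$ for all small
  $a>0$.
\end{corollary}

For comparison, the small $\BV$ theory only guarantees a time of order
$1/a$.

In the proof of Theorem~\ref{thm:sharp}, the boundary state is made to
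drift along the curve $b=0$, and it can be driven as far as the
assumptions hold. Consider the piston problem for an isentropic gas at
rest, in Lagrangian coordinates:
\begin{equation}
  \label{eq:piston}
  \left\{
    \begin{array}{l@{\qquad}l}
      \partial_t\tau-\partial_x\mathsf{v}=0,\quad
      \partial_t\mathsf{v}+\partial_xp(\tau)=0 & x>0\\
      \mathsf{v}(t,0+)=g(t) & t>0\\
      (\tau,\mathsf{v})(0,x)=(\tau_o,0) & x>0 .
    \end{array}
  \right.
\end{equation}
Here $\tau$ is the specific volume and $\mathsf{v}$ the velocity.

\begin{theorem}
  \label{thm:piston}
  Let $p$ be smooth on $]0,+\infty[$, with $p'<0<p''$. Let
  $\tau_o,\delta,T>0$ and let $\omega$ be a modulus that violates
  \eqref{eq:Dini}. Then there are $T_*\in\,]0,T[$ and a function
  $g\colon[0,T_*]\to[0,\delta]$, with modulus of continuity
  $\delta\,\omega$ and locally Lipschitz on $[0,T_*[$, such that
  \eqref{eq:piston} has a regular solution on $\mathbb{D}_{T_*}$ and
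  \[
    \lim_{t\to T_*-}\tau(t,0+)=+\infty .
  \]
\end{theorem}

\section{Proofs Related to Section~\ref{sec:Existence}}
\label{sec:ProofsExistence}

\begin{proof}[Proof of Proposition~\ref{prop:classes}]
  Set $r=t-s$ and $r'=t-s'$. The first bound follows from
  $r+r'\ge|s-s'|$. Where $r<r'$, the integrand in \eqref{eq:square} is
  at most $\omega(r')^2/r'^2$, which gives the second. In the
  variables $z=-\ln r$ and $z'=-\ln r'$, the kernel is at most
  $e^{-|z-z'|}$. Every function $y$ on an interval satisfies
  $\int|y(z+\zeta)-y(z)|^2dz\le|\zeta|\,V_2(y)^2$, whence
  \begin{equation}
    \label{eq:V2}
    \iint e^{-|z-z'|}\,|y(z)-y(z')|^2\,dz\,dz'\le2\,V_2(y)^2 .
  \end{equation}
  This is the third bound.
\end{proof}

In the rest of this section, $C$ and the constants in $O(\cdot)$
depend only on $f$, $b$ and $c$. After a linear change of the
independent variables and a restriction of $\Omega$, we have
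$\lambda_i(0)=(-1)^i$ and $|\dot\gamma|\le1-c$, and the speed of every
$i$-wave is within $1/4$ of $(-1)^i$. Throughout, $\{i,j\}=\{1,2\}$.

Let $v=(v_1,v_2)$ be Riemann coordinates that vanish at $0$, with
$\partial\lambda_i/\partial v_i>0$. Distances and variations are
measured in the maximum norm of these coordinates. The boundary
condition reads $v_2=\varphi(v_1,g)$, with $\varphi$ smooth and
$\varphi(0,0)=0$. Across an $i$-wave of size $\sigma$ with left state
$u$, the jumps are
\begin{equation}
  \label{eq:Lax}
  [v_i]=\sigma,\qquad [v_j]=\min\{\sigma,0\}^3\,\psi_i(u,\sigma),
\end{equation}
with $\psi_i$ smooth. We use the standard interaction estimates that
follow from \eqref{eq:Lax}, see \cite{BressanColombo} and
\cite[Section~2.2]{Glass}. If a $1$-wave $\alpha$ and a $2$-wave
$\beta$ cross and become $\alpha'$ and $\beta'$, then
\begin{equation}
  \label{eq:cross}
  |\alpha'-\alpha|\le C|\alpha|\,|\beta|^3,\qquad
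  |\beta'-\beta|\le C|\beta|\,|\alpha|^3 .
\end{equation}
If two $i$-waves $\sigma,\sigma'$ merge and produce waves
$\sigma_i,\sigma_j$, then
\begin{equation}
  \label{eq:merge}
  |\sigma_j|\le C|\sigma\sigma'|\,(|\sigma|+|\sigma'|),\qquad
  |\sigma_i-\sigma-\sigma'|\le C\,|\min\{\sigma_j,0\}|^3 .
\end{equation}

\paragraph{Front tracking.}
On the whole line we use the following algorithm. The datum is small
and piecewise constant, and its waves have total strength at most $V$,
with $V$ small. An $i$-front of size $\sigma$ joins two states related
by \eqref{eq:Lax}. It travels at the Rankine--Hugoniot speed if
$\sigma<0$, and at the mean of the values of $\lambda_i$ on its two
sides if $\sigma\ge0$. Speeds are altered by at most $\eps^2$, so that
fronts meet only in pairs. Each Riemann problem is solved with the
exact curves \eqref{eq:Lax}. An outgoing wave in the family of an
incoming front is kept as one front, even if its size is zero. It is
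the \emph{successor} of the incoming fronts of that family. All other
nonzero waves, including the initial ones, are \emph{newborn}. A
newborn rarefaction is cut into the least number of equal fronts of
size at most $\eps$. By Glimm's estimates, the total strength stays
below $CV$, and the sum of $|\sigma\sigma'|$ over all interactions is
at most $CV^2$.

Interactions do not accumulate. Indeed, the number of fronts increases
only when a rarefaction larger than $\eps$ is born, which happens
finitely often. Just before a first accumulation time this number is
therefore constant, and each interaction yields a $1$-front on the
left and a $2$-front on the right. Label the fronts from left to right
and consider the labels that interact infinitely often near a given
accumulation point. Eventually the smallest of them is a $1$-front and
the largest is a $2$-front. These move apart, a contradiction.

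Each front has exactly one successor, so the fronts of one family form
an ordered forest. We count a front among its own ancestors. A
\emph{contribution} is either the size of a newborn front, or the
difference between the size of a successor and the sum of the sizes of
its immediate predecessors. Contributions made at interactions are
called \emph{created}. The size of a front is the sum of the
contributions to its ancestors. The \emph{mass} of a set of
contributions is the sum of their absolute values. A \emph{block} is a
set of consecutive $i$-fronts at a given time. We use three facts.
\begin{enumerate}[(F1)]
\item At any earlier time, the ancestors of a block form a block,
  possibly empty. Disjoint blocks have disjoint ancestors.
\item In a set of $i$-fronts that contains the ancestors of its
  members and whose contributions have mass $\mu$, the sum of
  $|\sigma\sigma'|$ over all mergers is at most $\mu^2$. Indeed, two
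  contributions are joined at most once.
\item The $j$-fronts that cross a curve with speed within $1/2$ of
  $(-1)^i$ have total strength at most $CV$. Indeed, each contribution
  crosses it at most once.
\end{enumerate}

Two fronts of one family with nonnegative sizes can meet only if these
sizes are $O(\eps^2)$. A rarefaction does not grow when it meets a
shock of its own family. By \eqref{eq:cross} and (F3), crossings at
most double it. Hence the maximal size $\eps'$ of the rarefaction
fronts tends to $0$ with $\eps$. By \cite[Theorem~2.9 and
Lemma~9.1]{Bressan}, if the data converge in $\Lp1_{\mathrm{loc}}$,
then at each time the approximations $u^\eps$ converge in
$\Lp1_{\mathrm{loc}}$ to the corresponding trajectory of
$\mathcal{S}$.

In the next four lemmas, $\bar u$ is a constant state with coordinates
$\bar v$, and $|\bar u|$, $a$, $V$ are smaller than a constant that
depends only on $f$.

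\begin{lemma}
  \label{lem:sup}
  Assume that all states at time $0+$ are within $a$ of $\bar u$. Then
  $|u^\eps-\bar u|\le2a$ and the created contributions have mass at
  most $CaV^2$. Moreover, $v_i^\eps(t,x)$ is within $CaV$ of the
  $i$-th coordinate of a state present at time $0+$ at a point $y$
  with $|y-x+(-1)^it|\le t/2$.
\end{lemma}

\begin{proof}
  Let $a'=\sup|u^\eps-\bar u|$. All sizes are at most $2a'$, so the
  created mass is at most $Ca'V^2$. By \eqref{eq:Lax},
  $v^\eps_i(t,x)-v^\eps_i(t,-\infty)$ is the sum of the sizes of the
  $i$-fronts to the left of $x$, up to $O(a'^2V)$. Their initial
  ancestors are the $i$-fronts to the left of some state as in the
  statement. The same formula at time $0+$ shows that the two values
  of $v_i$ differ by at most $Ca'V$. Hence $a'\le a+Ca'V$, and
  $a'\le2a$.
\end{proof}

\paragraph{Interior estimates.}
With all derivatives and speeds evaluated at $\bar u$, set
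\[
  k_i=\frac{\partial\lambda_i}{\partial v_i},\qquad
  \rho_i(u)=1+\frac{\partial\lambda_i/\partial v_j}
  {\lambda_j-\lambda_i}\,(v_j-\bar v_j).
\]
For $\theta\ge0$ and a bounded open interval $I$, let
\[
  G_i(u;\theta;I)=\bigl(\theta\,k_i\,Dv_i-\rho_i(u)\,dx\bigr)^+(I),
\]
where $Dv_i$ is the derivative in $x$ and $(\cdot)^+$ is the positive
part of a measure.

\begin{lemma}
  \label{lem:step}
  Let $|u-\bar u|\le a$ and $\tv(u)\le V$ on $\R$. For $s>0$, let
  $I'=I-\lambda_i(\bar u)s+\,]{-Cas},Cas[$. Then
  \[
    G_i(\mathcal{S}_su;\theta+s;I)\le
    G_i(u;\theta;I')+C(\theta+s)\,a\,V .
  \]
\end{lemma}

\begin{proof}
  Start the algorithm from a sampling of $u$ with uniform error at
  most $\eps$. By Lemma~\ref{lem:sup}, $i$-fronts have speed
  $\lambda_i(\bar u)+O(a)$. So there are closed intervals $I(t)$, with
  $I(0)\subset I'$ and $I(s)=\overline I$, that no $i$-front enters
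  from outside. For a block $B$ of $i$-fronts, let $\sigma(B)$ be the
  sum of its sizes and $Y(B)$ the integral of $\rho_i(u^\eps)$ between
  its first and last front. Fix $n$ and set
  \[
    G^\eps(t)=\max\sum_B\bigl((\theta+t)\,k_i\,\sigma(B)-Y(B)\bigr),
  \]
  the maximum being over families of at most $n$ disjoint blocks in
  $I(t)$, the empty family included.

  At an interaction, replace the blocks by their ancestors. This does
  not increase $Y$, so $G^\eps$ grows by at most $(\theta+s)k_i$ times
  the created mass. An exit from $I(t)$ does not increase $G^\eps$.

  At a.e.~other time, $\dot G^\eps$ can be computed on any maximizing
  family. We choose one whose blocks begin and end with rarefactions,
  since removing an end front of nonpositive size does not lower the
  sum. These ends move with characteristic speed, up to
  $O(\eps+\eps')$. Thus
  \[
    \dot Y(B)=\sum_\nu
    \bigl([\rho_i\lambda_i]_\nu-\dot x_\nu[\rho_i]_\nu\bigr)
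    +O(\eps+\eps'),
  \]
  where the sum runs over the fronts $x_\nu$, of both families, lying
  between the ends. For an $i$-front the summand is
  $k_i\sigma_\nu+O(a|\sigma_\nu|)$. For a $j$-front the linear term
  vanishes by the choice of $\rho_i$, and the summand is
  $O(a|\sigma_\nu|)$. Hence $\dot G^\eps\le CaV+Cn(\eps+\eps')$ and
  \[
    G^\eps(s)\le G^\eps(0+)+C(\theta+s)\,aV+o(1).
  \]

  At time $0+$, associate to a family of blocks the function $\chi$
  that equals $1$ inside their spans and $0$ outside. At each end
  point, let $\chi$ be the fraction of the $i$-wave issued there that
  belongs to the family. By \eqref{eq:Lax},
  \[
    \sum_B\sigma(B)=\int\chi\,dDv_i^\eps(0)+O(a^2V)
    =\int\chi\,dDv_i+O(a^2V+n\eps).
  \]
  Since $0\le\chi\le1$, we get
  $G^\eps(0+)\le G_i(u;\theta;I')+C\theta a^2V+o(1)$.

  Finally, take $n$ disjoint compact intervals in $I$ at whose end
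  points $\mathcal{S}_su$ is continuous and, along a subsequence, is
  the limit of $u^\eps(s)$. Consider the blocks that they contain. By
  \eqref{eq:Lax}, the signed measure that defines
  $G_i(\mathcal{S}_su;\theta+s;I)$ gives their union a value at most
  $\liminf G^\eps(s)+C(\theta+s)a^2V$. Taking the supremum over such
  intervals and over $n$ ends the proof.
\end{proof}

From now on, $u$ is a regular solution with $|u|\le A$, and reference
states satisfy $|\bar u|\le CA$. The \emph{$i$-tube} of radius $r$ and
height $\theta$ below $(t,x)$ is the set
\[
  \bigl\{(s,y)\colon t-\theta\le s\le t,\
  |y-x+(-1)^i(t-s)|<3r\bigr\}.
\]

\begin{lemma}
  \label{lem:tube}
  Let this tube lie in the domain of $u$. Assume that
  $|u-\bar u|\le a$ on it, that the variation of $u$ on each of its
  horizontal sections is at most $V$, and that $A\theta/r$ is
  sufficiently small. Set $I=\,]x-r,x+r[$ and $e=C(1+\theta/r)\,aV$.
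  Then
  \begin{align}
    \bigl(Dv_i(t)-C\theta^{-1}dx\bigr)^+(I)&\le e,
    \label{eq:Oleinik}\\
    \bigl(Dv_i(t)\bigr)^+(I)&\le e+
    \tv\bigl(v_i(t-\theta);\text{bottom section}\bigr).
    \label{eq:transport}
  \end{align}
\end{lemma}

\begin{proof}
  We may assume $a\le CA$. Split $[t-\theta,t]$ into at most
  $1+10\theta/r$ steps of length at most $r/10$. In each step apply
  Lemma~\ref{lem:step} to the restriction of $u$ to the lower section,
  extended by constants. Going backwards from $I$, the intervals stay
  within $r+CA\theta\le2r$ of the axis of the tube. Hence each is
  determined by the section below it. For every $\theta_o\ge0$ we find
  \[
    G_i(u(t);\theta_o+\theta;I)\le
    G_i(u(t-\theta);\theta_o;\text{bottom section})
    +C(\theta_o+\theta)(1+\theta/r)\,aV .
  \]
  Take $\theta_o=0$ to get \eqref{eq:Oleinik}. Divide by $\theta_o$
  and let $\theta_o\to+\infty$ to get \eqref{eq:transport}.
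\end{proof}

\begin{lemma}
  \label{lem:L2}
  Let $[t-2r,t]\times[x-8r,x+8r]$ lie in the domain of $u$, and let
  the variation of $u$ on its sections be at most $V$. If $A$ and $V$
  are sufficiently small, then
  \[
    |u(t,x)-\bar u|^3\le C\,E,\qquad
    E=\sup_{t-2r\le s\le t}\ \frac1r\int_{x-8r}^{x+8r}
    |u(s,y)-\bar u|^2\,dy .
  \]
\end{lemma}

\begin{proof}
  Apply \eqref{eq:Oleinik} with $\theta=r$. If
  $m=v_i(t,x)-\bar v_i>e$, then
  $v_i(t,y)-\bar v_i\ge m-e-C(x-y)/r$ for $x-r<y<x$. Hence
  $(m-e)^3\le CE$. If $m<-e$, use the points $y>x$. In all cases
  \[
    |u(t,x)-\bar u|\le CE^{1/3}
    +CV\sup_{[t-r,t]\times[x-4r,x+4r]}|u-\bar u| .
  \]
  Repeat the argument at the points of the last rectangle with radius
  $r/2$, then with $r/4$, and so on. If $CV\le1/2$, we obtain the
  bound $C\sum_l2^{-l}(2^lE)^{1/3}\le CE^{1/3}$.
\end{proof}

\paragraph{The bootstrap assumption.}
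Let $T<+\infty$, let $u_o$ and $g$ have bounded variation, and let
$\delta>0$ be as in Theorem~\ref{thm:main}. We choose, in this order,
a small $\eta$, a large $K$, a small $\kappa\le c/(100K)$ and finally
$\delta_o$. We set
\[
  A=\delta^{1/5}.
\]
Constants denoted by $C_*$ may depend also on $\eta$, $K$ and
$\kappa$, but not on the data or on $T$. Choose $h>0$ such that $u_o$
and $g$ have variation at most $3\delta$ on each interval of length
$10K^2h$. With $d=x-\gamma(t)$, define
\[
  r(t,x)=\max\Bigl\{h,\frac{\min\{t,d\}}{K}\Bigr\},\qquad
  I(t,x)=\{y>\gamma(t)\colon|y-x|<r(t,x)\}.
\]
Assume that a regular solution exists on $\mathbb{D}_{T_1}$, with
$T_1\le T$, and that it satisfies there
\begin{equation}
  \label{eq:H}
  |u(t,x)|\le A,\qquad \tv\bigl(u(t);I(t,x)\bigr)\le\eta .
\end{equation}
We are going to improve both bounds.

\begin{proposition}
  \label{prop:TV}
  If \eqref{eq:H} holds, then $\tv(u(t);I(t,x))\le C\eta'$ on
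  $\mathbb{D}_{T_1}$, where $\eta'=\eta^2+K^{-1}+KA$.
\end{proposition}

\begin{proof}
  If $t\le K^2h$, the choice of $h$ and Proposition~\ref{prop:CG} give
  the bound $C\delta$. For later times we use that, on any interval,
  the variation of $v_i$ is at most twice its positive variation plus
  $2A$. Write $r=r(t,x)$.

  Suppose $t\ge Kh$ and $d\ge4r$. In the $1$-tube of radius $r$ and
  height $Kr/2$, the function $r(\cdot,\cdot)$ is at least $r/4$. So
  the sections have variation at most $C\eta$, and \eqref{eq:Oleinik}
  gives
  \begin{equation}
    \label{eq:TV1}
    \tv\bigl(v_1(t);I(t,x)\bigr)\le C\eta'
    \qquad\text{if } t\ge Kh,\ d\ge4r .
  \end{equation}
  If $\min\{t,d\}\ge Kh$, the $2$-tube of height $Kr/4$ gives the same
  bound for $v_2$. There remains the case $t>K^2h$ and $d<Kh$, in
  which $r=h$.

  We claim that
  \begin{equation}
    \label{eq:layer}
    \tv\bigl(u(s);\,]\gamma(s),\gamma(s)+8h[\,\bigr)\le C\eta'
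    \qquad\text{for } s\in[t/2,t].
  \end{equation}
  Let $M=20/c$ and $s_o=s-2Mh$. Start at time $s_o$ the front tracking
  algorithm with boundary of \cite[Section~4]{ColomboGuerra}, using
  the data on $]\gamma(s_o),\gamma(s_o)+10Mh[$. These determine the
  solution in the layer in \eqref{eq:layer} and have variation at most
  $C\eta$. The interaction potential is initially $O(\eta^2)$ and its
  total increase at the boundary is $O(\eta^2)$. Hence interactions in
  the interior create waves of total strength $O(\eta^2)$.

  Up to these waves and to nonphysical fronts, whose total strength is
  $O(\eps)$, the following holds. The $1$-fronts that are in the layer
  at time $s$, or that hit the boundary during $[s-Mh,s]$, descend
  from initial $1$-fronts at distance at least $10h$ from the
  boundary. By \eqref{eq:TV1} and \eqref{eq:Lax}, their total strength
  is $O(\eta')$. The $2$-fronts in the layer at time $s$ have left the
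  boundary during $[s-Mh,s]$. They come from reflections of the above
  $1$-fronts or from jumps of the boundary datum, so their total
  strength is $O(\eta'+\delta)$. Lower semicontinuity now gives
  \eqref{eq:layer}.

  If $d<5h$, then $I(t,x)$ lies in the layer. If $5h\le d<Kh$, use
  \eqref{eq:TV1} for $v_1$. For $v_2$, follow the $2$-tube of radius
  $h$ backwards until its axis is at distance $4h$ from the boundary.
  Its height is at most $Kh/c\le t/2$, and \eqref{eq:transport} and
  \eqref{eq:layer} give the result.
\end{proof}

\paragraph{Entropy estimates.}
Let $H_i$ be the entropy that equals $v_i^2$ on the $v_i$ axis and
vanishes on the other axis, and let $F_i$ be its flux. It is obtained
by solving a linear Goursat problem, see \cite[Chapter~12]{Dafermos}.
The relative quantities satisfy
\begin{align*}
  H_i(u|\bar u)&=H_i(u)-H_i(\bar u)-DH_i(\bar u)(u-\bar u)\\
  &=(v_i-\bar v_i)^2+O(A)\,|u-\bar u|^2,\\
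  F_i(u|\bar u)&=F_i(u)-F_i(\bar u)
  -DH_i(\bar u)\bigl(f(u)-f(\bar u)\bigr)\\
  &=(-1)^i(v_i-\bar v_i)^2+O(A)\,|u-\bar u|^2 .
\end{align*}
Let $W_1,W_2$ be smooth positive functions of $(t,x)$ with ratio in
$[1/C_*,C_*]$. Then $W_1H_1+W_2H_2$ is a combination, with nonnegative
coefficients, of the entropies $2C_*H_1+H_2$ and $H_1+2C_*H_2$, which
are strictly convex near $0$. Hence, for small $A$ and any Lipschitz
$\bar u=\bar u(t)$,
\begin{equation}
  \label{eq:entropy}
  \sum_iW_i\bigl(\partial_tH_i(u|\bar u)+\partial_xF_i(u|\bar u)\bigr)
  \le C\,(W_1+W_2)\,|\dot{\bar u}|\,|u-\bar u| .
\end{equation}
At the boundary, $|v_2-\bar v_2|\le C(|v_1-\bar v_1|+|g-b(\bar u)|)$
and $-1-\dot\gamma\le-c$. So there is $M_o$, depending only on $f$,
$b$ and $c$, such that the entering flux satisfies
\begin{equation}
  \label{eq:flux}
  \sum_iW_i\bigl(F_i(u|\bar u)-\dot\gamma\,H_i(u|\bar u)\bigr)
  \le C\,W_1\,|g-b(\bar u)|^2
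  \qquad\text{if } W_1\ge M_oW_2 .
\end{equation}

Take first $\bar u=0$, $W_1=M_o$ and $W_2=1$. Integration over a
backward domain of dependence shows that the integral of $|u(t)|^2$
over any interval of length $2t$ is at most $C\delta^2t$.
Lemma~\ref{lem:L2}, with radius $\min\{t,d\}/(40K)$, then yields
\begin{equation}
  \label{eq:top}
  |u(t,x)|^3\le C_*\,\delta^2\,(1+t/d)=C_*\,A^{10}\,(1+t/d).
\end{equation}

To go closer to the boundary, fix a point
$(t_*,x_*)=(t_*,\gamma(t_*))$ and a time $\bar t$ with
$t_*/2<\bar t<\min\{t_*,T_1\}$. For $t\in[t_*/4,\bar t\,]$ and a
parameter $\kappa'\in\,]\kappa/4,\kappa/2[$, set
\[
  D=D(t)=t_*-t,\qquad \Gamma(t)=x_*+(1-\kappa')D,\qquad
  w(t)=v_1(t,\Gamma(t)-).
\]
We also use $z=-\ln D$ as time variable, and call $z_o$ its value at
$t_*/4$. For a scalar function $y$, let
$\bar y(z)=\int_{z_o}^ze^{z'-z}y(z')\,dz'$. Then $d\bar y/dz=y-\bar y$
and
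\begin{equation}
  \label{eq:filter}
  \int|y-\bar y|^2dz\le
  \iint e^{-|z-z'|}\,|y(z)-y(z')|^2\,dz\,dz'+\|y\|^2_{\Lp\infty}.
\end{equation}
Let $\bar u(t)$ be the state with coordinates
$(\bar w,\varphi(\bar w,\bar g))$, so that $b(\bar u)=\bar g$. Define
\[
  N=|g-\bar g|^2+|w-\bar w|^2,\qquad
  E=e^{(z_o-z)/2}\,\delta^2+\int_{z_o}^ze^{(z'-z)/2}\,N(z')\,dz' .
\]
For $t'<t\le\bar t$ we have
$e^{-|z-z'|}dz\,dz'=D(t')^{-2}dt\,dt'$ and $2\bar t-t-t'\le2D(t')$. So
\eqref{eq:filter} gives
\begin{equation}
  \label{eq:g}
  \int|g-\bar g|^2\,dz\le4\,[g]_T^2+\|g\|_{\Lp\infty}^2\le5\delta^2 .
\end{equation}
This is the only estimate in which $[g]_T$ is needed.

\begin{lemma}
  \label{lem:sector}
  Let \eqref{eq:H} hold and let $t\in[t_*/2,\bar t\,]$. Denote by
  $\mathcal{R}(t)$ the set of points $(t',x)$ such that
  \[
    t-\tfrac{c}{10}D(t)\le t'\le t,\qquad
    \gamma(t')+\tfrac{c}{10}D(t)\le x\le
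    x_*+\bigl(1-\tfrac34\kappa\bigr)D(t').
  \]
  Then
  \[
    \frac1{D(t)}\int_{\gamma(t)}^{\Gamma(t)}|u(t,x)-\bar u(t)|^2\,dx
    +\sup_{\mathcal{R}(t)}|u-\bar u(t)|^3\le C_*\,E(t).
  \]
\end{lemma}

\begin{proof}
  Choose
  \[
    W_1=\frac{4M_o}{c^2}\,\frac{D}{(x_*+D-x)^2},\qquad
    W_2=\frac{D}{(x-x_*+D)^2}.
  \]
  Between $\gamma$ and $\Gamma$, both $DW_1$ and $DW_2$ lie in
  $[1/C_*,C_*]$. Moreover, $W_1\ge M_oW_2$ along $\gamma$, and
  $(\partial_t+(-1)^i\partial_x)W_i=-W_i/D$. Set
  $\mathcal{E}=\int_\gamma^\Gamma\sum_iW_i\,H_i(u|\bar u)\,dx$. The
  flux that enters through $\Gamma$ is
  \[
    \kappa'\,W_1(w-\bar w)^2-(2-\kappa')\,W_2(v_2-\bar v_2)^2
    +O(A)(W_1+W_2)|u-\bar u|^2\le\frac{C_*N}{D}.
  \]
  Since $|\dot{\bar u}|\le C\sqrt N/D$, \eqref{eq:entropy} and
  \eqref{eq:flux} give
  \[
    \frac{d\mathcal{E}}{dz}\le
    -(1-C_*A)\,\mathcal{E}+C_*N+C_*\sqrt{N\mathcal{E}}
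    \le-\frac12\,\mathcal{E}+C_*N .
  \]
  At $z_o$ we have $\bar u=0$ and $\mathcal{E}\le C_*\delta^2$. Thus
  $\mathcal{E}\le C_*E$, which bounds the integral in the statement.
  If $\max\{z_o,z-1\}\le z'\le z$, then $E(z')\le2E(z)$ and
  $|\bar u(z')-\bar u(z)|^2\le CE(z)$. Now apply Lemma~\ref{lem:L2} at
  the points of $\mathcal{R}(t)$, with the constant state $\bar u(t)$
  and radius $\kappa D(t)/100$. The rectangles involved lie between
  $\gamma$ and $\Gamma$, and by \eqref{eq:H} their sections have
  variation at most $\eta$.
\end{proof}

The central step is to control the outgoing invariant $w$.

\begin{proposition}
  \label{prop:cone}
  If \eqref{eq:H} holds, then $\kappa'$ can be chosen so that, on
  $[t_*/4,\bar t\,]$,
  \begin{equation}
    \label{eq:cone}
    \|w\|_{\Lp\infty}^2+\int N\,dz\le C_*\,A^{10/3}.
  \end{equation}
\end{proposition}

\begin{proof}
  Set $t_0=t_*/2$, $D_l=D(t_l)$ and $t_{l+1}=t_l+\kappa D_l$. Let
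  $J_l=\,]p_l,q_l[$ be the section at time $t_l$ of the cone
  \[
    \mathcal{K}=\{(t,x)\colon|x-x_*-D(t)|<\kappa D(t)\},
  \]
  and let $B_l=\,]p_l-4\kappa D_l,p_l]$. Wave speeds are within $CA$
  of $\pm1$, and $A$ is much smaller than $\kappa$. So the data on
  $B_l\cup J_l$ determine the solution in $\mathcal{K}$ between $t_l$
  and $t_{l+1}$. By \eqref{eq:H}, their variation is at most $\eta$.

  We construct approximations $u^\eps$ in finitely many steps, one for
  each $t_l\le\bar t$, passing to subsequences in $\eps$ when needed.
  At time $t_l$, $l\ge1$, we keep the fronts in $J_l$, delete all the
  others, and put on $B_l$ a new approximation of the exact solution
  $u(t_l)$. We extend the result by constants and run the algorithm
  until $t_{l+1}$.

  Precisely, $u^\eps(t_l-)$ will converge to $u(t_l)$ in $\Lp1(J_l)$.
  So we can move $p_l$ to the right by $o(1)$ in such a way that the
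  two functions differ by $o(1)$ at $p_l$. We partition $B_l$ by
  points $x_0<\dots<x_n=p_l$, with mesh at most $\eps D_l$, such that
  $u(t_l)$ oscillates by less than $\eps$ on each $[x_{m-1},x_m[$. On
  this interval we assign the value $u(t_l,x_{m-1})$. The fronts
  issued from $x_1,\dots,x_n$ are called \emph{fresh}. At time $t_0$
  we sample all of $B_0\cup J_0$ in this way. The resulting fronts are
  called fresh too, except for the $1$-fronts in $J_0$, which are
  called \emph{original}.

  A $1$-front is \emph{outer} if it has a fresh ancestor, and
  \emph{inner} otherwise. Outer fronts stay to the left of $\Gamma$
  and are deleted at the end of their step. A \emph{tree} $\tree$ is
  the set of the ancestors of a $2$-front that is deleted, or that is
  present at the last time considered. Let $\mu(\tree)$ be the mass of
  its contributions and set
  \[
    Z=\sum_\tree\mu(\tree)^3 .
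  \]

  We prove by induction on $k$ that, for small $\eps$, the
  construction up to time $t_k$ satisfies
  \begin{equation}
    \label{eq:induction}
    Z\le A^{5/3},\qquad
    \sup_{J_l}|u^\eps(t_l)|\le2A,\qquad
    \sum_{\text{fronts in }J_l}|\sigma|\le C_1\eta
    \qquad(l\le k),
  \end{equation}
  where $C_1$ depends only on $f$. For $k=0$ no step has been made and
  we set $Z=0$. Assume \eqref{eq:induction}, with $t_k\le\bar t$, and
  perform the next step. In all steps, the total strength is $O(\eta)$
  and, by Lemma~\ref{lem:sup}, the amplitude is $O(A)$. Hence
  $u^\eps\to u$ in $\mathcal{K}$ up to time $\min\{t_{k+1},\bar t\}$.

  \smallskip\noindent\emph{1. Trees.} The $2$-fronts cross the cone
  with relative speed close to $2$, so each tree lives for at most six
  steps. Its members form a block at any time, since a $2$-front lying
  between two of them is forced to merge with them. Let
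  $\mathrm{f}_l(\tree)$ be the strength of its fresh fronts at time
  $t_l$. Let $\mathrm{n}_l(\tree)$ be the strength of its fronts born
  in mergers of $1$-fronts during step $l$. By (F3), the sum of
  $|\alpha\beta|$ over all crossings that involve $\tree$ is at most
  $C\eta\,\mu(\tree)$. By \eqref{eq:cross}, \eqref{eq:merge} and (F2),
  the contributions to $\tree$ that are not births have mass at most
  $CA\,\mu(\tree)$. Therefore
  \begin{equation}
    \label{eq:mu}
    \mu(\tree)\le2\sum_l
    \bigl(\mathrm{f}_l(\tree)+\mathrm{n}_l(\tree)\bigr).
  \end{equation}
  Contributions to $1$-fronts are created in three ways: at mergers
  within a tree, at crossings with a tree, and at mergers of
  $1$-fronts that give birth to a shock of a tree. The fronts of
  $\tree$ have size at most $\mu(\tree)$. By the same estimates, each
  of the three ways creates a mass at most $C\mu(\tree)^3$. Hence
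  \begin{equation}
    \label{eq:created}
    \text{the created contributions to $1$-fronts have mass at most }
    CZ .
  \end{equation}

  \smallskip\noindent\emph{2. The trace on $\Gamma$.} Let $w^\eps$ be
  the trace of $v_1^\eps$ on $\Gamma$ for $t>t_0$, and let $w^\eps=w$
  before. Over a time interval after $t_0$, the increment of $w^\eps$
  is the sum of the sizes of the $1$-fronts that cross $\Gamma$, plus
  $O(|\beta|^3)$ for each $2$-front $\beta$ that crosses it. Each line
  of successors crosses $\Gamma$ at most once, so the cubic terms
  total at most $CZ$. The original ancestors of these $1$-fronts form
  a block, and disjoint time intervals give disjoint blocks. By
  \eqref{eq:top} and \eqref{eq:Lax}, the sum of the sizes in a block
  of original fronts is at most $C_*A^{10/3}$ in absolute value. The
  total strength of the original fronts is at most $1$. With
  \eqref{eq:created} we find, from time $t_0$ on,
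  \begin{equation}
    \label{eq:trace}
    V_2(w^\eps)^2+\|w^\eps\|_{\Lp\infty}^2\le C_*A^{10/3}+CZ^2 .
  \end{equation}
  Before $t_0$ we have $|w|\le C_*A^{10/3}$ by \eqref{eq:top}, and
  this period has length less than $1$ in the variable $z$. By
  Fubini's theorem we can choose $\kappa'$ such that $w^\eps\to w$
  a.e. Then \eqref{eq:V2}, \eqref{eq:filter}, \eqref{eq:g},
  \eqref{eq:trace} and $Z\le A^{5/3}$ give \eqref{eq:cone} up to time
  $t_k$. The times $t_l$ are equally spaced in $z$, so the numbers
  $E_l=E(t_l)$ satisfy
  \begin{equation}
    \label{eq:sumE}
    \sum_{l\le k}E_l\le C_*A^{10/3}.
  \end{equation}

  \smallskip\noindent\emph{3. The fresh data.} Cover $B_l$ with
  intervals of radius $\kappa D_l/100$. The $2$-tubes of height
  $cD_l/10$ below them lie in $\mathcal{R}(t_l)$. By
  Lemma~\ref{lem:sector} and \eqref{eq:Oleinik},
  \begin{equation}
    \label{eq:fresh}
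    \sup_{B_l}|u(t_l)-\bar u(t_l)|
    +\bigl(Dv_2(t_l)-CD_l^{-1}dx\bigr)^+(B_l)\le C_*E_l^{1/3}.
  \end{equation}
  Here $C$ does not depend on $\kappa$. Let
  $y=v_2(t_l)-\bar v_2(t_l)$. Since $|y-y'|^3\le4|y^3-y'^3|$ for all
  real $y,y'$, we have $V_3(y)^3\le4\,\tv(y^3)$. We bound the positive
  variation of $y^3$ by \eqref{eq:fresh} and obtain
  \begin{equation}
    \label{eq:V3}
    V_3\bigl(v_2(t_l);B_l\bigr)^3
    \le\frac{C}{D_l}\int_{B_l}y^2\,dx+C_*E_l\le C_*E_l .
  \end{equation}
  For $l=0$, both estimates hold on $B_0\cup J_0$ with reference state
  $0$. This follows from \eqref{eq:top} and the $\Lp2$ bound that
  precedes it, because $\delta^2\le2E_0$.

  \smallskip\noindent\emph{4. The mass of a tree.} Follow the
  successors of the first and of the last fresh front of $\tree$ at
  time $t_l$, until they merge. This takes a time at most
  $6\kappa D_l$. Let $Y$ be their maximal distance. Their speeds
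  differ by at most $C(\mu(\tree)+\eps+\nu(t))$, where $\nu(t)$ is the
  strength of the $1$-fronts between them. Apply (F3) to the
  translates of the left curve by distances in $[0,Y]$ and integrate
  over these distances. This gives $\int\nu\,dt\le C\eta Y$. As $\eta$
  is small,
  \begin{equation}
    \label{eq:width}
    Y\le C\kappa D_l\,\bigl(\mu(\tree)+\eps\bigr).
  \end{equation}

  Let $\sigma_m$ be the size of the $2$-wave issued from $x_m$ at time
  $t_l$. By \eqref{eq:Lax} and \eqref{eq:fresh}, there are $e_m\ge0$
  with $\sum_me_m\le C_*E_l^{1/3}+o(1)$ and
  \[
    \bigl|\sigma_m-Dv_2(t_l)(\,]x_{m-1},x_m])\bigr|\le e_m,\qquad
    \sigma_m\le C\,\frac{x_m-x_{m-1}}{D_l}+e_m .
  \]
  The fresh fronts of $\tree$ at time $t_l$ are the whole $2$-waves
  issued from the points $x_m$ in an interval
  $I_l(\tree)=\,]x_{m'},x_{m''}]$, possibly empty, and possibly a part
  of a rarefaction fan at either end. Different trees have disjoint
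  intervals. Let $e_l(\tree)$ be the sum of the corresponding $e_m$,
  each partial fan being counted with the fraction that belongs to
  $\tree$. The positive sizes of these fronts add up to at most
  $C(Y/D_l+\eps)+e_l(\tree)$. The sum of all their sizes is at least
  $Dv_2(t_l)(I_l(\tree))-e_l(\tree)$. Using \eqref{eq:width},
  \[
    \mathrm{f}_l(\tree)\le C\kappa\,\mu(\tree)+C\eps
    +\bigl|Dv_2(t_l)(I_l(\tree))\bigr|+3\,e_l(\tree).
  \]
  Insert this in \eqref{eq:mu}, where at most six values of $l$ occur.
  For small $\kappa$ the first term is absorbed by the left hand side.
  So is the second, except for trees with $\mu(\tree)\le C\eps$, which
  contribute $o(1)$ to $Z$. Let
  $\mathrm{n}_l=\sum_\tree\mathrm{n}_l(\tree)$. We take cubes, add
  over the trees and use \eqref{eq:V3}. Up to time $t_{k+1}$,
  \begin{equation}
    \label{eq:Z}
    Z\le C_*\sum_{l\le k}E_l+C\sum_{l\le k}\mathrm{n}_l^3+o(1).
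  \end{equation}

  \smallskip\noindent\emph{5. Mergers of $1$-fronts.} Let $X_l$ be the
  sum of the following quantities in step $l$: the products
  $|\sigma\sigma'|$ at mergers of two inner fronts, the strengths of
  the inner fronts that merge with outer ones, and the mass created in
  the first family. The contributions to inner fronts have total mass
  at most $C\eta$. This follows from \eqref{eq:created} up to $t_k$
  and from Lemma~\ref{lem:sup} in the last step. Hence, by (F2),
  $\sum_{l\le k}X_l\le1$.

  Up to an error at most $X_l$, the size of an outer front in step $l$
  is the sum of the sizes in a block of fresh $1$-fronts. By
  \eqref{eq:fresh}, it is thus at most $C_*E_l^{1/3}+X_l+o(1)$ in
  absolute value. The sum of $|\sigma\sigma'|$ over one step is at
  most $1$, so \eqref{eq:merge} gives
  \[
    \mathrm{n}_l\le C_*E_l^{1/3}+CX_l+o(1).
  \]
  Lemma~\ref{lem:sup} gives also $\mathrm{n}_l\le CA$. Therefore
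  $\mathrm{n}_l^3\le C_*E_l+CA^2X_l+o(1)$. By \eqref{eq:sumE} and
  \eqref{eq:Z},
  \[
    Z\le C_*A^{10/3}+CA^2+o(1)\le A^{5/3}.
  \]

  \smallskip\noindent\emph{6. End of the induction.} The $1$-fronts in
  $J_{k+1}$ are inner, so their strength is at most that of the
  original fronts plus $CZ$. The $2$-fronts there come from the last
  six steps, so their strength is at most that of the corresponding
  fresh fronts plus $CA$. This gives the third bound in
  \eqref{eq:induction}, with $C_1$ independent of $k$.

  On $J_{k+1}$, the function $v_1^\eps$ differs from $w^\eps(t_{k+1})$
  by the sum of the sizes in a block of inner fronts, plus $O(Z)$. By
  \eqref{eq:created} and \eqref{eq:trace},
  $|v_1^\eps|\le C_*A^{5/3}\le2A$ there. For $v_2^\eps$, apply the
  last statement of Lemma~\ref{lem:sup} backwards in time. Within six
  steps we reach a newly sampled state, or a state in the fan between
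  two such states. So $|v_2^\eps|\le A+CA\eta+o(1)\le2A$.

  This proves \eqref{eq:induction} for $k+1$. After the last step, the
  argument in part~2 gives \eqref{eq:cone} up to $\bar t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let first $T<+\infty$, let the data have bounded variation, and
  assume \eqref{eq:H} on $\mathbb{D}_{T_1}$. By \eqref{eq:top},
  $|u|\le C_*A^{10/3}$ where $d\ge ct/5$. At a point $(\bar t,x)$ with
  $d<c\bar t/5$, choose $t_*=\bar t+5d/c$. Then
  $(\bar t,x)\in\mathcal{R}(\bar t)$. Proposition~\ref{prop:cone}
  gives $|\bar u|\le C_*A^{5/3}$ and $E\le C_*A^{10/3}$. By
  Lemma~\ref{lem:sector},
  \begin{equation}
    \label{eq:improved}
    |u|\le C_*A^{10/9}\qquad\text{on }\mathbb{D}_{T_1}.
  \end{equation}

  Let $T_1\le T$ be the largest time up to which a regular solution
  exists and satisfies \eqref{eq:H}. It is positive by the choice of
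  $h$. Suppose $T_1<T$. By \eqref{eq:H} and Proposition~\ref{prop:CG},
  the solution can be continued from any $t<T_1$ for a time $h/C$,
  hence beyond $T_1$. Its total variation stays finite, since the tail
  of $u_o$ has small variation. Proposition~\ref{prop:TV} and
  \eqref{eq:improved} hold also at $T_1$, by lower semicontinuity. On
  sufficiently short intervals, the variation of $u(T_1)$ is then at
  most $3C_*A^{10/9}$. So, for a short time after $T_1$,
  Proposition~\ref{prop:CG} gives
  \[
    |u|\le C_*A^{10/9},\qquad \tv\bigl(u(t);I(t,x)\bigr)\le C\eta' .
  \]
  In view of the order in which $\eta$, $K$, $\kappa$ and $\delta_o$
  are chosen, these bounds imply \eqref{eq:H}, a contradiction. Hence
  $T_1=T$. This proves 3), together with 1) and 2) for such data. If
  $T=+\infty$, or if $g$ is only locally of bounded variation, apply
  the result on each $[0,T']$ with $T'<T$.

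  We also need an estimate at the boundary. Define
  \[
    \Delta(t,D)=\operatorname*{ess\,sup}_{cD/10<y<cD/2}
    \bigl|b\bigl(u(t,\gamma(t)+y)\bigr)-g(t)\bigr| .
  \]
  By Lemma~\ref{lem:sector}, $\Delta(t,t_*-t)^3\le C_*(E+N)$.
  Integrate in $z$, use \eqref{eq:cone} and let $\bar t\to t_*$. Then
  integrate over $t_*\in\,]0,T'[$, with $T'<T$. The result is
  \begin{equation}
    \label{eq:Hardy}
    \int_0^{T'}\!\!\int_0^{\min\{t,T'-t\}}
    \Delta(t,D)^3\,\frac{dD}{D}\,dt\le C_*\,T' .
  \end{equation}

  For general data, let $g^n(t)=n\int_0^{1/n}g(t+s)\,ds$ on $[0,T_n]$,
  where $T_n=\min\{n,T-1/n\}$. By Minkowski's inequality,
  $[g^n]_{T_n}\le[g]_T$. Choose $u_o^n\in\BV$ converging to $u_o$ in
  $\Lp1_{\mathrm{loc}}$, with
  $\|u^n_o\|_{\Lp\infty}\le\|u_o\|_{\Lp\infty}$. The corresponding
  regular solutions satisfy 1), 2) and \eqref{eq:Hardy}. By 2) and the
  equation, they are uniformly $\Lp1$ Lipschitz in time on compact
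  subsets of the interior of $\mathbb{D}_T$. By Helly's theorem, a
  subsequence converges in $\Lp1_{\mathrm{loc}}$ for every $t$. The
  limit $u$ is a weak entropy solution, satisfies 1) and 2), and is
  continuous in $\Lp1_{\mathrm{loc}}$ for $t>0$.

  The weak form of the equation and of the entropy inequality, with
  the initial datum included, pass to the limit. Hence
  $u(t)\rightharpoonup u_o$ as $t\to0$, and
  $\limsup_{t\to0}\int H(u(t))\,\chi\le\int H(u_o)\,\chi$ for the
  strictly convex entropy $H=H_1+H_2$ and all test functions
  $\chi\ge0$ supported in $]\gamma(0),+\infty[$. So $u(t)\to u_o$ in
  $\Lp1_{\mathrm{loc}}$.

  By Fatou's lemma, $u$ satisfies \eqref{eq:Hardy}. Thus, for
  a.e.~$t$,
  \[
    \bigl|b\bigl(u(t,\gamma(t)+y)\bigr)-g(t)\bigr|^3\,\ln5
    \le\int_{2y/c}^{10y/c}\Delta(t,D)^3\,\frac{dD}{D}
    \longrightarrow0\qquad\text{as }y\to0+ ,
  \]
  which is the boundary condition.
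\end{proof}

\section{Proofs Related to Section~\ref{sec:Sharp}}
\label{sec:ProofsSharp}

The construction below uses only Proposition~\ref{prop:CG}. Let
$\mathcal{U}$ be a compact arc of the curve $\{b=0\}$ such that \Hf,
\Hg, \Hb, \HS\ hold with each of its points in place of $0$. Constants
may now depend on $\mathcal{U}$, and norms are Euclidean. In the
notation \eqref{eq:Lax}, condition \HS\ at $U$ means
$\psi_2(U,0)\ne0$. Changing the signs of $b$ and $g$ if necessary, we
assume $\partial b/\partial v_2>0$.

Suppose that the solution equals $U\in\mathcal{U}$ near the boundary.
Let the boundary datum jump from $0$ to a small $a>0$, and later back
to $0$. We call this a \emph{pulse}. The first jump emits a $2$-shock
whose strength is comparable to $a$. The second emits a
$2$-rarefaction and leaves a state $U'$ with $b(U')=0$. By
\eqref{eq:Lax}, only the shock changes $v_1$. So, for a suitably
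oriented regular parameter $\xi$ on the curve $\{b=0\}$,
\begin{equation}
  \label{eq:pulse}
  a^3/C\le\xi(U')-\xi(U)\le C\,a^3 .
\end{equation}

Let $\Lambda$ bound all wave speeds and $|\dot\gamma|$, and set
$I(t,D)=\,]\gamma(t),\gamma(t)+5\Lambda D[$. Suppose that $g$ has been
defined on $[0,t]$, with $g(t)=0$. We say that $(t,D,U)$ is a
\emph{configuration} if $b(U)=0$ and if, with $g$ extended by zero,
the regular solution exists up to time $t+D$. Its \emph{size} $e$ and
its \emph{error} $m$ are
\[
  e=\sup_{I(t,D)}\|u(t)-U\|+\tv\bigl(u(t);I(t,D)\bigr),\qquad
  m=\frac{1}{5\Lambda D}\int_{I(t,D)}\|u(t)-U\|\,dx .
\]
Note that $m\le e\le m+2\,\tv(u(t);I(t,D))$.

\begin{lemma}
  \label{lem:stage}
  There are $\eta,\theta\in\,]0,1/8[$ and $L\ge1$ with the following
  property. Let $(t,D,U)$ be a configuration with $U\in\mathcal{U}$
  and $e\le\eta$. Let $0<\theta'\le\theta$. Let either $0<a\le\eta/2$
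  and $0<\ell\le aD$, or $a=\ell=0$. Then $g$ can be continued up to a
  time $t'\in[t+D/3,t+D/2]$, with $0\le g\le a$ and, if $a>0$, with
  Lipschitz constant $a/\ell$, so that there is a configuration
  $(t',\theta'D,U')$, with error $m'$, satisfying
  \begin{gather*}
    a^2/L\le\xi(U')-\xi(U)\le L\,a^2,\\
    m'\le\frac{L}{\theta'}\Bigl(m+\frac{\ell}{D}\Bigr),\qquad
    \tv\bigl(u(t');I(t',\theta'D)\bigr)\le
    \frac{\eta\,\theta'}{4\,\theta}.
  \end{gather*}
  Moreover, $b(u(t',\gamma(t')+))=0$. On $[t,t']$, the trace of $u$ at
  the boundary is within $1$ of $U$, and within $Le$ of $U$ if $a=0$.
\end{lemma}

\begin{proof}
  If $a>0$, let $n$ be the integer part of $\eta/a$. Divide
  $[t,t+D/4]$ into $2n$ equal intervals. Let $g^\sharp$ be alternately
  $a$ and $0$ on them, and $0$ afterwards. If $a=0$, let
  $g^\sharp=0$. Call $u^\sharp$ the solution with boundary datum
  $g^\sharp$ and $u^\sharp(t)=U$.

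  The states produced by the $n$ pulses are within
  $C(a+na^3)\le Ca$ of $U$, so the speeds of the emitted waves differ
  by at most $Ca$. When a wave is emitted, the previous one is already
  at distance at least $caD/(8\eta)$. For small $\eta$, no two waves
  meet before $t+D$. Thus $u^\sharp$ consists of these waves alone.
  For $s\in[t+D/3,t+D/2]$, it equals a constant $U'$ on
  $]\gamma(s),\gamma(s)+cD/12[$. The bounds on $\xi(U')$ follow from
  \eqref{eq:pulse}.

  Obtain $g$ from $g^\sharp$ by replacing each jump with a linear ramp
  of duration $\ell$ that starts at the jump. This is possible because
  $\ell\le D/(8n)$. We have $\|g-g^\sharp\|_{\Lp1}\le\ell$ and
  $\tv(g)\le2\eta$ after time $t$. Proposition~\ref{prop:CG} applies
  to $g$ and to the restriction of $u(t)$ to $I(t,D)$, extended by
  $U$. Up to time $t+D$, we use the resulting solution within distance
  $3\Lambda D$ of the boundary. At distances larger than $2\Lambda D$
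  we use the solution that corresponds to $g$ extended by zero. By
  finite propagation speed the two agree on the overlap. This gives a
  regular solution up to $t+D$, and 1) in Proposition~\ref{prop:CG}
  gives the bounds on its trace.

  By 3) in the same proposition, there is $t'\in[t+D/3,t+D/2]$ at
  which the boundary condition holds and
  $\tv(u(t');I(t',\theta'D))\le C\eta\theta'$. Choose $\theta$ with
  $C\theta\le1/4$ and $5\Lambda\theta\le c/12$. Then $u^\sharp(t')=U'$
  on $I(t',\theta'D)$, and 2) gives the bound on $m'$. Finally,
  $t'+\theta'D\le t+D$.
\end{proof}

The error may grow geometrically when the lemma is iterated. We
therefore group its applications into \emph{rounds}, and reset the
error in each round. Fix a large integer $\beta$. Let $N$ be a large
integer and let $a=0$ or $e^{-N}\le a\le\eta/2$. A round of order $N$
and amplitude $a$ starts from a configuration of size
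$e_o\le\eta$ with $e^{-N}\le D\le1$, and has three parts.
\begin{enumerate}
\item Apply the lemma with zero amplitude and
  $\theta'=e^{-\beta N}/D$. Then replace $U'$ by the trace
  $u(t',\gamma(t')+)$. This changes $\xi$ by at most $Ce_o$. The new
  configuration has scale $e^{-\beta N}$ and size at most
  $Ce^{-(\beta-1)N}$.
\item Apply the lemma $N$ times with amplitude $a$, $\theta'=\theta$
  and, if $a>0$, $\ell=e^{-2\beta N}$. For large $\beta$, we have each
  time $\ell/D\le e^{-\beta N}\theta^{-N}\le e^{-N}$ and
  \[
    m\le(2L/\theta)^N
    \bigl(Ce^{-(\beta-1)N}+e^{-\beta N}\theta^{-N}\bigr)\le e^{-2N}.
  \]
  In particular the size stays below $\eta/2+e^{-2N}\le\eta$, so the
  iteration is legitimate. It increases $\xi$ by at least $Na^2/L$.
\item Apply the lemma with zero amplitude and $\theta'=e^{-N}$. The
  final configuration has size at most $Ce^{-N}$ and scale at least
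  $e^{-2\beta N}$.
\end{enumerate}
All this holds as long as the reference states remain in
$\mathcal{U}$, and also if the amplitude is switched to zero during
part~2. A round of order $N$ can be followed by one of order
$2\beta N$. The quantity $t+D$ never increases.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
  Choose $\xi$ with $\xi(0)=0$ and a small $\xi_o>0$ such that
  $\mathcal{U}=\{|\xi|\le2\xi_o\}$ is an arc as above. Let $2\rho_o$
  be the minimum of $\|U\|$ on the part of $\mathcal{U}$ where
  $\xi\ge\xi_o$. That i) implies ii) follows from
  Theorem~\ref{thm:main} and Proposition~\ref{prop:classes}.

  Assume that \eqref{eq:Dini} fails, and let $\delta,T>0$. We may
  suppose $\delta\le\eta/2$ and $L\delta^2\le\xi_o$. Start from the
  configuration $(0,D,0)$, of size zero, with $D<\min\{1,T\}$. Perform
  rounds of orders $N_k=(2\beta)^kN_0$, with $N_0$ large, and
  amplitudes
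  \[
    a_k=\delta\,\min\bigl\{1,\omega(e^{-N_{k+1}})\bigr\}.
  \]
  Replace $a_k$ by $0$ whenever it is less than $e^{-N_k}$. Since
  \[
    \int_{e^{-N_{k+2}}}^{e^{-N_{k+1}}}\omega(r)^2\,\frac{dr}{r}
    \le4\beta^2\,N_k\,\omega(e^{-N_{k+1}})^2 ,
  \]
  we have $\sum_kN_ka_k^2=+\infty$. The first parts of the rounds
  change $\xi$ by at most $C\sum_ke^{-N_k}$ in total, which is small.
  So $\xi$ exceeds $\xi_o$ after finitely many applications of the
  lemma. At that point, complete the current round with zero amplitude
  and stop. All reference states lie in $\mathcal{U}$. At the final
  time, which is less than $T$, the norm of the solution exceeds
  $\rho_o$ on an interval.

  Extend $g$ by zero. It is Lipschitz, and $0\le g\le\delta$. Its part
  $g_k$ built in round $k$ satisfies, by the concavity of $\omega$,
  \[
    |g_k(s)-g_k(s')|\le a_k\min\bigl\{1,e^{N_{k+1}}|s-s'|\bigr\}
    \le\delta\,\omega(|s-s'|).
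  \]
  The function $g=\max_kg_k$ has the same modulus. By the uniqueness
  of regular solutions, ii) fails.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:life}]
  By Proposition~\ref{prop:classes} with $\omega(r)=a\min\{r,2\}$, we
  have $[g]_T^2\le Ca^2(1+\ln T)$ for $T\ge1$. The lower bound follows
  from Theorem~\ref{thm:main}.

  For the upper bound, let $N$ be the least integer larger than
  $L\xi_o/a^2$, and let $\ell=e^{-2\beta N}$. For small $a$ we have
  $a\ge e^{-N}$. The curve $t\mapsto\ell\,\gamma(t/\ell)$ satisfies
  \Hg\ with the same constant. With this boundary, perform one round
  of order $N$ and amplitude $a$ from $(0,1,0)$, switching the
  amplitude to zero once $\xi>\xi_o$. The norm of the solution exceeds
  $\rho_o$ before time $1$, and $g$ has Lipschitz constant $a/\ell$.
  Dilate $t$ and $x$ by the factor $1/\ell$. This gives
  $T(a)\le e^{2\beta N}$.
\end{proof}

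\begin{proof}[Proof of Theorem~\ref{thm:piston}]
  Here $\gamma=0$, $b=\mathsf{v}$, and the curve $\{b=0\}$ consists of
  the states at rest. Conditions \Hf, \Hg, \Hb\ hold near each of
  them. Let $\mathsf{c}=\sqrt{-p'}$. A pulse of height $a$ first
  compresses the gas from $\tau$ to $\tau_1<\tau$ through a shock, and
  then expands it to $\tau'$ through a rarefaction, where
  \[
    a^2=(\tau-\tau_1)\int_{\tau_1}^{\tau}\mathsf{c}^2,\qquad
    a=\int_{\tau_1}^{\tau'}\mathsf{c}\,.
  \]
  Therefore
  \[
    a^2-\Bigl(\int_{\tau_1}^\tau\mathsf{c}\Bigr)^2
    =\frac12\int_{\tau_1}^\tau\!\int_{\tau_1}^\tau
    \bigl(\mathsf{c}(y)-\mathsf{c}(y')\bigr)^2\,dy\,dy' .
  \]
  As $\mathsf{c}'\ne0$, the right hand side is comparable to $a^4$. So
  \HS\ holds, and \eqref{eq:pulse} holds with $\xi=\tau$ on every
  compact arc. Since $\mathsf{c}$ decreases, one value of $\Lambda$
  serves for all the arcs used below.

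  For $n=0,1,2,\dots$, repeat the construction in the proof of
  Theorem~\ref{thm:sharp} on the arc $\tau_o/2\le\tau\le\tau_o+n+2$,
  until the reference state passes $\tau_o+n+1$. On each arc, cap the
  amplitudes as its constants require. Before moving to the next arc,
  append rounds of zero amplitude until the size of the configuration
  is small with respect to the constants of that arc. Then restart
  with $N_0$ so large that $e^{-N_0}\le D$. These choices can be made
  so that the first parts of all the rounds change $\tau$ by less than
  $\min\{1,\tau_o\}/4$ in total.

  The times of the configurations increase to some $T_*<T$, since
  $t+D$ never increases. We obtain a regular solution on
  $\mathbb{D}_{T_*}$ and a locally Lipschitz function
  $g\colon[0,T_*[\,\to[0,\delta]$. As before, $g$ has modulus
  $\delta\,\omega$, so it extends continuously to $T_*$. The specific
  volume of the reference states tends to $+\infty$. By
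  Lemma~\ref{lem:stage}, the trace at the piston stays within distance
  $1$ of these states. Hence $\tau(t,0+)\to+\infty$.
\end{proof}

\end{document}
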